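\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\cat}{cat_{LS}}
\DeclareMathOperator{\syscat}{cat_{sys}}
\DeclareMathOperator{\stsys}{stsys}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\sysh}{sysh}
\DeclareMathOperator{\pisys}{sys\pi}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\RP{{\mathbb{RP}}}
\def\gm{{\mathcal G}}
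\def\VV{{\mathcal V}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\wt{\widetilde}
\def\ov{\overline}

\begin{document}

\title[The classification of systolic inequalities]
{Expanders, Abel--Jacobi fibers, and the classification of systolic
inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every closed manifold, we determine which products of systoles
give curvature-free lower bounds for the volume. All such bounds
follow from three inequalities of Gromov, attached to essential
manifolds, to rational cup products, and to fibers of Abel--Jacobi
maps in finite covers. This yields a homotopy-theoretic formula for
the systolic category, with no restriction on the fundamental group
or on orientability. As applications, we find orientable
$4$-manifolds whose systolic category is smaller than their
Lusternik--Schnirelmann category, and we disprove the inequality
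conjectured by Katz and Rudyak for $\RP^2\times S^m$.
\end{abstract}

\maketitle

\tableofcontents

\section{Systolic inequalities and systolic category}

In 1983, M.~Gromov \cite{Gr} found three ways to bound the volume of a
closed manifold from below by a product of systoles, with a constant
independent of the metric. The first applies to essential manifolds,
the second uses cup products, and the third uses fibers of the
Abel--Jacobi map.

M.~Katz and Yu.~Rudyak \cite{KR1,KR2} defined the systolic category
$\syscat$ as the largest number of factors in a bound of this kind.
They showed that it equals the Lusternik--Schnirelmann (LS) category
in dimensions at most~$3$. This led them to expect new inequalities,
in which a fundamental group couples the $1$-systole to higher
systoles. Their test cases were $\RP^2\times S^m$ and the
$4$-manifolds with non-free fundamental group. Together with
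A.~Dranishnikov \cite{DKR2}, they bounded $\syscat$ in terms of the
cohomological dimension of the fundamental group, and left open
whether the two categories can differ for an orientable $4$-manifold.

We prove that Gromov's list is complete, provided that the third
construction is also applied in finite covers.

Throughout, $M$ is a closed connected smooth manifold of dimension
$n\ge3$, with fundamental group $\pi$ and orientation character $w$.
It is \emph{essential} if $[M]$ has non-zero image in
$H_n(\pi;\Z^w)$. Let $\Lambda\cong\Z^b$ be the quotient of $H_1(M;\Z)$
by its torsion, and let $\psi:M\to T=\R^b/\Lambda$ be the Abel--Jacobi
map. For a finite regular cover $M'$ of $M$, the map $\psi$ lifts to
$M'\to T'=\R^b/\Lambda'$, where $\Lambda'$ is the image of
$\pi_1(M')$. We call $j$ an \emph{Abel--Jacobi degree} of $M$ if
\[
H^j(T';A)\to H^j(M';A)
\]
is non-zero for some such $M'$ and some $A\in\{\Z,\Z_2\}$ over which
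$M'$ is orientable. In other words, for some projection of $T'$ to a
$j$-torus, the typical fiber in $M'$ is not null-homologous. Let
$h(M)$ be the largest Abel--Jacobi degree not exceeding $n-2$; thus
$h(M)=0$ if $b=0$. Let $\cl_\Q M$ be the rational cup-length.

\begin{theorem}\label{t:formula}
For every closed manifold $M$ of dimension $n\ge 3$,
\[
\syscat M=
\begin{cases}
n &\text{if $M$ is essential},\\
\max\{h(M)+1,\ \cl_\Q M\} &\text{if $M$ is inessential, orientable},\\
h(M)+1 &\text{if $M$ is inessential, non-orientable}.
\end{cases}
\]
\end{theorem}

A more precise statement, which identifies all the inequalities, is
Theorem~\ref{t:main} below. The second and third of Gromov's
inequalities involve stable systoles. Our next result shows that
without them, his inequality for essential manifolds is the only one.

\begin{theorem}\label{t:unstable}
There is a constant $C(M)$, equal to zero if $M$ is inessential, with
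the following property. For all $L,\eps>0$, the manifold $M$ has a
metric of volume at most $C(M)+\eps$ in which
\begin{enumerate}
\item every non-contractible loop has length at least $1$;
\item for $2\le k\le n-1$, every homologically non-trivial $k$-cycle
over $\Z$ or $\Z_2$, in every covering space of $M$, has volume at
least $L$.
\end{enumerate}
\end{theorem}

Theorem~\ref{t:formula} settles the test cases mentioned above; see
Corollaries \ref{c:four} and~\ref{c:rp}.

\begin{theorem}\label{t:four}
There are closed orientable $4$-manifolds with $\cat=3$ and
$\syscat=2$, and others with $\cat=3$ and $\syscat=1$. Furthermore,
$\syscat(\RP^2\times S^m)=1$ for all $m\ge2$.
\end{theorem}

We now recall the definitions of \cite{KR2,DKR2}. The infimum of the
empty set is $\infty$.

\begin{definition}
Let $\gm$ be a Riemannian metric on $M$. The homotopy systole
$\pisys_1$ is the least length of a non-contractible loop. The stable
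systole $\stsys_k$ is the least stable norm of a class of infinite
order in $H_k(M;\Z)$. For $k\ge2$, let $\sysh_k$ be the infimum of the
volumes of homologically non-trivial Lipschitz $k$-cycles, over $\Z$
or $\Z_2$, in all regular covering spaces of $M$. Put
\[
\sys_1=\min\{\pisys_1,\stsys_1\},\qquad
\sys_k=\min\{\sysh_k,\stsys_k\}.
\]
A partition $\kappa=(k_1,\dots,k_d)$ of $n$ is \emph{categorical} if
there is a constant $C$ such that
$\sys_{k_1}\cdots\sys_{k_d}\le C\vol(M,\gm)$ for all $\gm$. The largest
size $d$ of a categorical partition is $\syscat M$.
\end{definition}

The partition $(n)$ is always categorical.

\begin{definition}\label{d:basic}
The \emph{basic partitions} of $M$ are the following:
\begin{enumerate}
\item $(1,\dots,1)$, if $M$ is essential;
\item $(k_1,\dots,k_d)$ with $d\ge2$, if there are classes in
$H^{k_i}(M;\Q)$ whose product is non-zero in $H^n(M;\Q)$;
\item $(1,\dots,1,n-j)$, with $j$ ones, if $1\le j\le n-2$ and $j$ is
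an Abel--Jacobi degree.
\end{enumerate}
\end{definition}

For positive numbers $L=(L_1,\dots,L_{n-1})$, put
$L^\kappa=L_{k_1}\cdots L_{k_d}$ and
\[
\VV(L)=\inf\{\vol(M,\gm):\ \sys_k(M,\gm)\ge L_k
\text{ for }1\le k\le n-1\}.
\]

\begin{theorem}\label{t:main}
There is a constant $C=C(M)$ such that, for all $L$,
\[
C^{-1}\max_{\kappa} L^\kappa\ \le\ \VV(L)\ \le\ C\max_{\kappa}L^\kappa,
\]
where $\kappa$ ranges over the basic partitions of $M$. If there are
none, then $\VV(L)=0$.
\end{theorem}

The lower bound is essentially Gromov's, and the upper bound is our
contribution. Several special cases of it are known. I.~Babenko
\cite{Ba1} proved the converse of Gromov's inequality for essential
manifolds. M.~Brunnbauer \cite{Br} treated powers of a single stable
systole, and products of higher stable systoles on non-orientable
manifolds; see also \cite{DR}. Systolic freedom over $\Z$ was
developed in \cite{BaK,KS,Ba2}. M.~Freedman \cite{Fr} found the first
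examples of freedom over $\Z_2$, on $S^1\times S^2$ and
$S^2\times S^2$. Under bounded local geometry, freedom in dimension
and codimension one is severely limited \cite{ABG}; our metrics obey
no such bounds.

The proof maps $M$ to a product of many small Eilenberg--Mac\,Lane
complexes, twisted over a model of $B\pi$. The fundamental class then
splits into finitely many kinds of cap products. Those corresponding
to basic partitions require a definite volume. We show that all the
others can be represented with arbitrarily small volume.

Several ingredients have precedents. Pulling metrics back after Hopf
cancellation goes back to \cite{Ba1}. The use of expansion for torsion
coefficients is due to Freedman \cite{Fr}. Freedman and M.~Hastings
\cite{FH} obtained freedom from quantum codes, and the groups $G,G'$
of Section~\ref{s:exp} form such a code. Gluing copies of a cycle
along a graph of large girth is an idea of Babenko and F.~Balacheff
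\cite[Theorem~III]{BB}. In Section~\ref{s:group} we combine it with
multicommodity flows on expanders, cf.~\cite{LR}.

The definition of $\sys_k$ includes stable systoles of $M$ only. This
suggests the following.

\begin{question}
How does Theorem~\ref{t:main} change if $\sys_k$ also includes the
stable systoles of all finite covers of $M$?
\end{question}

Section~\ref{s:gromov} contains the lower bound. In Sections
\ref{s:metrics} and~\ref{s:det} we reduce the upper bound to an
estimate for certain twisted homology classes of $\pi$. These classes
are estimated in Sections \ref{s:exp}--\ref{s:aj}. The theorems and
their applications are proved in Section~\ref{s:ls}.

\section{Gromov's inequalities}\label{s:gromov}

\begin{prop}\label{p:lower}
Every basic partition is categorical.
\end{prop}

\begin{proof}
For essential manifolds, Gromov proved $\pisys_1^n\le C\vol$; see
\cite{Gr}, and \cite{KR1} for the formulation with twisted
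coefficients. For a non-zero cup product in top degree, he proved
$\prod\stsys_{k_i}\le C\vol$; see \cite[7.4.C]{Gr} and \cite{BK}.

For the third type we follow \cite[7.5.B]{Gr} and \cite{IK}. Let $M'$
and $A$ be as in the definition of an Abel--Jacobi degree. The stable
norm on $H_1(M;\R)$ is dual to the comass norm on $H^1(M;\R)$
\cite{Fe}. Non-zero vectors of $\Lambda'$ have norm at least
$\stsys_1$. By Mahler's transference theorem, the dual lattice
$H^1(T';\Z)$ has a basis represented by closed $1$-forms on $M$ of
pointwise norm at most $C_b/\stsys_1$.

The products of $j$ basis elements span $H^j(T';A)$, so one of them is
non-zero in $H^j(M';A)$. Integrating the corresponding forms gives a
map $M'\to\R^j/\Z^j$ with Jacobian at most $(C_b/\stsys_1)^j$. Its
regular fibers are dual to that product, and hence non-zero in
$H_{n-j}(M';A)$. The coarea formula yields
$\stsys_1^j\,\sysh_{n-j}\le C_b^j\vol(M')$.
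\end{proof}

\section{Metrics from cycles}\label{s:metrics}

We fix some conventions. The letter $A$ stands for $\Z$ or $\Z_2$, and
$|r|=1$ for the non-zero $r\in\Z_2$. Tensor products are over $\Z$ and
carry the diagonal action of $\pi$. For a $\pi$-module $V$, we write
$V^w$ for $V$ with the action multiplied by $w$, and $V_\pi$ for the
coinvariants. A $\pi$-set $\Omega$ defines a covering
$(\wt M\times\Omega)/\pi$ of $M$, with chain complex
\[
C_*(M;A[\Omega])=(C_*(\wt M)\otimes A[\Omega])_\pi .
\]
The kernel of $\pi\to\Lambda$ is denoted by $N$.

A \emph{complex} is a $\Delta$-complex, a finite product of
$\Delta$-complexes, or the quotient of such a product by a free action
on its cells. A \emph{form} on a complex assigns a constant
non-negative quadratic form to each open cell. These may be
degenerate, and they need not agree along faces. The volume of a
Lipschitz chain is computed using, at each point, the form of the open
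cell containing that point.

The next two lemmas are versions of standard tools,
cf.~\cite{Ba1,BaK,Br}.

\begin{lemma}\label{l:ff}
Let a group act on a pair of $\Delta$-complexes $(K,K_0)$, with
finitely many orbits of simplices outside $K_0$, and let $k\ge1$. Any
invariant form on $K_0\cup K^{(k)}$ has an invariant extension to $K$
with the following property. In the quotient of $K$ by any subgroup,
every Lipschitz $k$-cycle (or loop, if $k=1$) can be deformed into the
image of $K_0\cup K^{(k)}$ without increasing its volume. The
extension can be taken as large as we wish on the remaining simplices.
\end{lemma}

\begin{proof}
We define the form on the simplices of dimension $m>k$ outside $K_0$
by induction on $m$. The forms on their faces are bounded by a
multiple of the standard form. Project an $m$-simplex radially to its
boundary from a random point near the barycenter. Almost every such
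point misses a given Lipschitz $k$-chain, and on average the standard
volume of the chain grows by a bounded factor \cite{FF}. Give the
simplex a large multiple of the standard form. Then some choice of
center does not increase the volume. To deform a cycle, apply such
projections in order of decreasing dimension.
\end{proof}

\begin{lemma}\label{l:hopf}
Let $E$ be a complex with a form, and let $f:M\to E$ induce an
isomorphism of fundamental groups. Let $c=\sum c_e e$ be a cellular
cycle representing $f_*[M]\in H_n(E;\Z^w)$, and let $\eps>0$. Then
there are a piecewise linear map $f'\simeq f$ and a smooth metric
$\gm$ on $M$ such that $\gm$ dominates the pullback of the form by
$f'$, and
\[
\vol(M,\gm)\le\sum|c_e|\vol(e)+\eps .
\]
\end{lemma}

\begin{proof}
Deform $f$ into $E^{(n)}$ and make it transverse to the centers of the
$n$-cells. Counting preimages of centers in the oriented manifold
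$\wt M$ gives a cycle homologous to $c$. We can change this cycle by
the boundary of any $(n+1)$-cell, by adding the null-homotopic
attaching map of that cell to $f$ on a small ball. So we may assume
that it equals $c$.

Now apply Hopf's cancellation \cite{Ep}. Suppose that a center in
$\wt E$ has two preimages of opposite signs. Join them by an arc which
embeds in $M$ and avoids all other preimages of centers. A ball around
this arc represents zero in
\[
\pi_n(\wt E^{(n)},\wt E^{(n-1)})=H_n(\wt E^{(n)},\wt E^{(n-1)}),
\]
where we use $n\ge3$. Hence both preimages can be removed. Eventually
the center of $e$ has exactly $|c_e|$ preimages. Expanding small
neighborhoods of the centers, we obtain a piecewise linear map $f'$
that covers each open $n$-cell $e$ exactly $|c_e|$ times.

Choose a smooth triangulation of $M$ on whose simplices $f'$ is
affine, and a background metric $\gm_0$. On the open $n$-simplices,
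add a small multiple of $\gm_0$ to the pullback form. On a thin
neighborhood of the $(n-1)$-skeleton, use a fixed large multiple of
$\gm_0$. A partition of unity gives $\gm$.
\end{proof}

\section{Detectors and an upper bound for the volume}\label{s:det}

Identify $\Lambda$ with the standard lattice in Euclidean $\R^b$.

\begin{definition}
A \emph{base} is a finite simplicial complex $Y$, possibly
disconnected, with a form, a principal $\pi$-covering $\wt Y$, and an
equivariant map $\psi:\wt Y\to\R^b$, such that
\begin{enumerate}
\item every loop of length less than $1$ lifts to a loop in $\wt Y$;
\item $\psi$ is affine and $1$-Lipschitz on each simplex.
\end{enumerate}
\end{definition}

We fix one base $B$ once and for all. Triangulate $T$ by affine
simplices, and triangulate $M$ so that the Abel--Jacobi map can be
taken simplicial. Choose a representative $\tau$ of each
$\Lambda$-orbit of simplices of $\R^b$, and put
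\[
\wt B=\wt M\sqcup\bigsqcup_\tau\pi\times\tau .
\]
Then $\psi:\wt B\to\R^b$ is simplicial, and every simplex of $\R^b$ is
the image of a simplex of the same dimension. Make all simplices of
$B$ regular, with a common edge length. We take this length so large
that $\psi$ is $1$-Lipschitz on simplices, and that in each skeleton
of $B$ all loops of length less than $2$ are contractible.

A \emph{weight} on a $\pi$-module $V$ is an invariant function
$|\cdot|:V\to[0,\infty)$ vanishing only at $0$. For
$\xi\in(V\otimes A[\Omega])_\pi$, put
\[
\|\xi\|=\inf\Big\{\sum|r_i|\,|v_i|\ :\
\xi=\sum v_i\otimes r_i\omega_i,\quad r_i\in A,\ \omega_i\in\Omega\Big\}.
\]
We call $\sum|r_i||v_i|$ the cost of the expression. A class
$u\in H^k(M;V)$ pairs with $\zeta\in H_k(M;A[\Omega])$ to give
$\la u,\zeta\ra\in(V\otimes A[\Omega])_\pi$.

\begin{definition}
Let $2\le k\le n-1$. An \emph{ordinary detector} of degree $k$ is a
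module $V$, with a weight taking finitely many values in $[0,1]$, and
a class $u\in H^k(M;V)$, such that
\[
\|\la u,\zeta\ra\|\ge1\quad\text{for all $A$, $\Omega$ and all }
0\ne\zeta\in H_k(M;A[\Omega]).
\]
The \emph{stable detector} of degree $k$ is the trivial module
$V=H_k(M;\Q)$ with its tautological class $u$. Its weight is a fixed
norm, which is at least $1$ on non-zero integral classes.
\end{definition}

For example, let $V_0=C_k(\wt M)/\partial C_{k+1}(\wt M)$, with its
tautological class and with weight $1$ on all non-zero elements. Since
$H_k(M;A[\Omega])$ embeds in $(V_0\otimes A[\Omega])_\pi$, this is an
ordinary detector. We call it the \emph{standard} one.

Suppose that one ordinary detector has been chosen in each degree.
Order these together with the stable detectors. A \emph{word} $s$ is a
non-decreasing sequence of detectors $(V_i,u_i)$, $1\le i\le m$, whose
degrees $k_i$ have sum at most $n$. Repetitions and the empty word are
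allowed. Put
\[
j=n-\sum k_i,\qquad W_s=(V_1\otimes\dots\otimes V_m)^w,\qquad
L^s=L_1^jL_{k_1}\cdots L_{k_m}.
\]
Let $t_s\in H_j(\pi;W_s)$ be the image of
$(u_1\smile\dots\smile u_m)\frown[M]$.

The \emph{cost} of a $j$-chain in a base, with coefficients in $W_s$,
is the infimum of $\sum\vol(\sigma)|v_1|\cdots|v_m|$ over its
expressions as a sum of terms
$\pm\sigma\otimes v_1\otimes\dots\otimes v_m$. Let $\cost(s)$ be the
infimum of the costs of all cycles representing $t_s$, in all bases.
Using $B$, we see that it is finite.

\begin{prop}\label{p:upper}
For any choice of the ordinary detectors,
\[
\VV(L)\le\sum_s\cost(s)\,L^s .
\]
\end{prop}

\begin{proof}
For each word, choose a base $Y_s$ and a cycle $z_s$ representing
$t_s$, with an expression of cost less than $\cost(s)+\eps$.

\emph{Step 1: a common base.} Embed the disjoint union of $M$ and all
the $Y_s$ in a finite connected simplicial complex $X$ with
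fundamental group $\pi$, compatibly with the coverings. Do this so
that each $z_s$ is homologous in $X$ to the corresponding cap product.
This is possible because $\pi$ is finitely presented and homologies in
$B\pi$ have compact support.

Extend $\psi$ from the $\wt Y_s$ to an equivariant map on $\wt X$,
affine on simplices. Give the edges outside the $Y_s$ length greater
than $1$, and extend the form by Lemma~\ref{l:ff} with $k=1$. Take all
these forms so large that $\psi$ is $1$-Lipschitz on simplices. A loop
of length less than $1$ deforms into the union of the $Y_s$ and
$X^{(1)}$. It then misses a point of each new edge, so it can be
pushed off these edges. Thus it is contractible, and $X$ is a base.

\emph{Step 2: the fibers.} For a detector $(V,u)$ of degree $k$, let
$K$ be the $\Delta$-complex whose $i$-simplices are the $V$-valued
simplicial $k$-cocycles on $\Delta^i$. The zero cocycles form a
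contractible subcomplex $K_0$ with a single vertex $*$, and $K$
retracts equivariantly to $K_0$. The simplices outside $K_0$ have
dimension at least $k$, so $K$ is simply connected. The $k$-simplices
are the elements $[v]$, $v\in V$.

Let $\ov C(K)$ be the kernel of $C_*(K)\to C_*(K_0)$. It vanishes
below degree $k$, and the map $[v]-[0]\mapsto v$ identifies
$\ov C_k/\partial\ov C_{k+1}$ with $V$. After ordering the vertices of
$M$, a cocycle representing $u$ gives an equivariant map
$\wt M\to K$.

For a word $s$, the map $\wt M\to\wt X\times K_1\times\dots\times K_m$
and projection give a class $d_s$ of degree $n$ in the complex
\[
D_s=\big(C_*(\wt X)\otimes\ov C(K_1)\otimes\dots\otimes\ov C(K_m)
\otimes\Z^w\big)_\pi .
\]
Let $\hat z_s\in D_s$ be obtained from the chosen expression for $z_s$
by replacing each $v_i$ with $[v_i]-[0]$. We claim that $d_s$ has a
representative
\begin{equation}\label{e:lead}
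\pm\hat z_s+(\text{terms over simplices of $X$ of dimension}<j).
\end{equation}
Indeed, the maps $\ov C_{k_i}(K_i)\to V_i$ define a surjective chain
map from $D_s$ to $C_*(X;W_s)$, lowering degrees by $n-j$. By the
definition of cup and cap products, it sends $d_s$ to $\pm[z_s]$. So
$d_s$ has a representative whose image is exactly $\pm z_s$. Consider
its part over the $j$-simplices. By right exactness of the tensor
product, this part differs from $\pm\hat z_s$ by the boundary, taken
in the factors $K_i$, of a chain over $j$-simplices. Subtracting the
full boundary of that chain gives \eqref{e:lead}.

Now replace each $K$ by an invariant subcomplex containing $K_0$ and
finitely many other orbits of simplices. Choose it to contain the
image of $\wt M$ and all the chains just used. Put the zero form on
$K_0$, give $[v]$ volume $|v|$, and extend by Lemma~\ref{l:ff}.

\emph{Step 3: the volume.} Let $\mu$ be a large integer, and put
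\[
E=\Big(\wt X\times\prod K^\mu\Big)\Big/\pi ,
\]
where the product is over all detectors. Use the product form, with
lengths in $X$ multiplied by $L_1$, and lengths in each factor $K$ of
degree $k$ multiplied by $(L_k/\mu)^{1/k}$. The maps above give
$f:M\to E$, which is an isomorphism on fundamental groups.

The complex $C_*(K)$ is the equivariant direct sum of $\Z*$, a
contractible complex, and $\ov C(K)$. Hence $f_*[M]$ is a sum indexed
by the sets of $K$-factors of total degree at most $n$. A set spelling
the word $s$ contributes $d_s$, with the other coordinates equal to
$*$. A word of length $m$ arises from at most $\mu^m$ sets.

In \eqref{e:lead}, the chain $\hat z_s$ has volume at most
$(\cost(s)+\eps)L^s\mu^{-m}$. In every other term, some factor $K_i$
contributes a simplex of dimension greater than $k_i$. So these terms
have volume $o(\mu^{-m})$. Lemma~\ref{l:hopf} now gives $f'$ and $\gm$
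with
\[
\vol(M,\gm)\le\sum_s(\cost(s)+\eps)L^s+\eps+o(1)
\qquad(\mu\to\infty).
\]

\emph{Step 4: the systoles.} Projecting to the base $X$, we see that
non-contractible loops have length at least $L_1$. Also, an integral
$1$-cycle with class $\lambda\in\Lambda$ has length at least
$L_1|\lambda|$. Thus $\sys_1\ge L_1$.

Let $z$ be a $k$-cycle with class $\zeta\in H_k(M;A[\Omega])$, where
$k\ge2$, and let $(V,u)$ be a detector of degree $k$. Through $f'$,
each of its $\mu$ factors gives a cycle in $(K\times\Omega)/\pi$.
Deform this cycle by Lemma~\ref{l:ff}. Its multiplicities on the
$k$-simplices then give an expression for $\la u,\zeta\ra$. Hence its
volume, before scaling, is at least $\|\la u,\zeta\ra\|$.

For non-negative quadratic forms $q_i$ on $\R^k$ with $k\ge2$,
Minkowski's determinant inequality gives
\[
\Big(\det\sum q_i\Big)^{1/2}\ge
\Big(\sum(\det q_i)^{1/k}\Big)^{k/2}\ge\sum(\det q_i)^{1/2}.
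\]
Summing over the $\mu$ factors, we obtain
$\vol(z)\ge L_k\|\la u,\zeta\ra\|$. The ordinary detector therefore
gives $\sysh_k\ge L_k$. For the stable detector, take $A=\Z$ and let
$\Omega$ be a point. By the triangle inequality,
$\|\la u,\zeta\ra\|$ is at least the norm of $\zeta$ in $H_k(M;\Q)$.
Applying this to multiples of $\zeta$ gives $\stsys_k\ge L_k$.
\end{proof}

\section{Expanders and products of higher systoles}\label{s:exp}

An \emph{enlargement} of an ordinary detector $(V,u)$ is an ordinary
detector $(V',u')$ with a module map $V\to V'$ that sends $u$ to $u'$
and does not increase weights. An enlargement does not increase the
cost of any word.

\begin{lemma}\label{l:code}
Let $G$ be an abelian group with trivial $\pi$-action, and let
$(f_x)_{x\in J}$ and $(\theta_e)_{e\in\mathcal E}$ be finite families
in $G$. Put $y=\sum f_x$, and let $d>0$. Suppose that, for every
$F\subset\mathcal E$ with $|F|<d$, at least half of the $x\in J$ admit
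a homomorphism $\lambda_x:G\to\Z$ with
\[
\lambda_x(f_x)=1,\qquad \lambda_x(f_{x'})=0\ \ (x'\ne x),\qquad
\lambda_x(\theta_e)=0\ \ (e\in F).
\]
Then every ordinary detector has an enlargement $V\to V\otimes G$,
$v\mapsto v\otimes y$, in which
\[
|v\otimes f_x|\le 2|v|/|J|,\qquad |v\otimes\theta_e|\le1/d .
\]
\end{lemma}

\begin{proof}
Take the largest weight bounded by $1$ that satisfies these bounds and
$|v\otimes y|\le|v|$. Suppose that $\la u,\zeta\ra\otimes y$ has an
expression of cost less than $1$. No element of weight $1$ occurs in
it. So its terms involve elements $v\otimes y$, $v\otimes f_x$ and
$v\otimes\theta_e$, of weights $|v|$, $2|v|/|J|$ and $1/d$
respectively. The set $F$ of the indices $e$ that occur has fewer than
$d$ elements.

Let $c_0$ be the cost of the terms with $y$, and $c_x$ the cost of
those with $f_x$. Among the $x$ given by the hypothesis, there is one
with $c_x\le(2/|J|)\sum_{x'}c_{x'}$. Applying $\lambda_x$, we obtain an
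expression for $\la u,\zeta\ra$ of cost $c_0+|J|c_x/2<1$. Hence
$\zeta=0$.
\end{proof}

We construct such groups from graphs. Fix $\rho\ge1$, and choose
elements $\alpha_r,\beta_r,\gamma_r\in\SL_2(\Z)$, $1\le r\le\rho$,
that freely generate a free group. For a large prime $p$, put
$J=\SL_2(\mathbb F_p)$ and $D=|J|$.

Let $\Gamma$ be the following oriented graph. Its vertices are the
\emph{terminals} $x\in J$ and the pairs $(r,x)$. For each $r$ and $x$
it has four edges \emph{of index} $r$:
\begin{align*}
&\text{\emph{inner edges}}&&(r,x)\to(r,x\alpha_r),&&(r,x)\to(r,x\beta_r);\\
&\text{\emph{legs}}&&x\to(r,x),&&(r,x\gamma_r)\to x .
\end{align*}
Let $\mathcal F$ be the group of integral $1$-cycles of $\Gamma$ in
which, for each terminal $x$, all the legs at $x$ have the same
coefficient. Put $G=\Hom(\mathcal F,\Z)$. The coefficient of an edge
$e$ is an element $\theta_e\in G$. For the legs at $x$ we denote it by
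$f_x$, and we put $y=\sum f_x$. By construction,
\[
\Theta=\sum_e e\otimes\theta_e\in C_1(\Gamma;G)
\]
is a cycle.

The sum of all the legs belongs to $\mathcal F$. Evaluating on it and
dividing by $D$ gives a homomorphism
\begin{equation}\label{e:rational}
G\to\Q,\qquad f_x\mapsto1/D,\quad y\mapsto1,\quad
\theta_e\mapsto0\ \text{ for inner edges $e$}.
\end{equation}

\begin{lemma}\label{l:graph}
For fixed $\rho$, the girth $\ell$ of $\Gamma$ tends to infinity with
$p$. There is $c>0$ such that, for all large $p$, the group $G$
satisfies the hypothesis of Lemma~\ref{l:code}, with $\mathcal E$ the
set of inner edges and $d=cD$.
\end{lemma}

\begin{proof}
The graph $\Gamma$ is a covering, with group $J$, of a fixed finite
graph. The fundamental group of the latter is the free group on the
$\alpha_r,\beta_r,\gamma_r$. A non-trivial element of $\SL_2(\Z)$ stays
non-trivial modulo all large primes, so $\ell\to\infty$.

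We use the theorem of Bourgain and Gamburd \cite{BG}: if a finite
subset of $\SL_2(\Z)$ generates a non-elementary subgroup, then the
associated Cayley graphs of $\SL_2(\mathbb F_p)$, for large $p$, form
an expander family. The inner edges of index $r$ form such a graph. So
there is $c'>0$ such that, in each of these graphs, every set $U$ of
at most $D/2$ vertices has at least $c'|U|$ boundary edges.

Remove a set $F$ of fewer than $c'D/8$ inner edges. Summed over $r$,
the components with at most $D/2$ vertices contain at most
$2|F|/c'<D/4$ vertices. For each $r$ there is at most one larger
component. Hence, for at least half of the $x\in J$, the vertices
$(r,x)$ and $(r,x\gamma_r)$ are joined outside $F$ for every $r$.
These $\rho$ paths and the legs at $x$ form an element of
$\mathcal F$. Evaluation on it is the required $\lambda_x$.
\end{proof}

\begin{prop}\label{p:product}
Suppose that $s$ has length at least $2$ and contains an ordinary
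detector. Then $\cost(s)$ can be made arbitrarily small by enlarging
the ordinary detectors.
\end{prop}

\begin{proof}
Fix an expression for a cycle in $B$ representing $t_s$. We rewrite
two of the factors in each of its finitely many terms.

Suppose first that $s$ also contains a stable detector. Replace an
ordinary factor $v$ and a stable factor $v'$ by $av$ and $a^{-1}v'$,
where $a$ is a large integer. Since $|av|\le1$, the cost is $O(1/a)$.

Otherwise $s$ has two ordinary factors. Take $\rho=1$, so that
$\mathcal F$ is the whole cycle group of $\Gamma$. Put
\[
G'=C_1(\Gamma)/\ker(y:\mathcal F\to\Z),
\]
and let $y'\in G'$ be the class of a cycle on which $y=1$. Any set of
fewer than $\ell$ edges is a forest, so $y$ extends to a homomorphism
$C_1(\Gamma)\to\Z$ vanishing on it. Thus Lemma~\ref{l:code} applies to
$G'$, with the single element $y'$ as the first family, the edges as
the second, and $d=\ell$. Moreover,
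\[
\sum_e\theta_e\otimes e=y\otimes y'
\quad\text{in }G\otimes G'=\Hom(\mathcal F,G'),
\]
because both sides send a cycle $z$ to $y(z)y'$.

Enlarge every ordinary detector by $G$ and then by $G'$. The two
factors can now be rewritten as
\[
(v\otimes y\otimes y')\otimes(v'\otimes y\otimes y')
=\sum_e(v\otimes\theta_e\otimes y')\otimes(v'\otimes y\otimes e).
\]
There are $4D$ summands, and their two factors have weights $O(1/D)$
and at most $1/\ell$. The cost is $O(1/\ell)$.
\end{proof}

\section{Fundamental group and graphs of large girth}\label{s:group}

The remaining words cannot be made cheap by changing the coefficients
alone, so we also change the base. Let $\bar t_s$ be the image of
$t_s$ in $H_j(T;(W_s)_N)$. The next proposition says that, in effect,
only $\bar t_s$ has to be paid for.

\begin{prop}\label{p:base}
Let $s$ be a word with $j\ge1$.
\begin{enumerate}
\item Suppose that $s$ is a single ordinary detector. Let
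$z_0\in C_j(B;W_s)$ be a chain such that $\psi_*z_0$ is a cycle
representing $\bar t_s$. Then, for every $\eps>0$, there is an
enlargement after which $\cost(s)\le2\cost(z_0)+\eps$.
\item Suppose that $s$ is a non-empty word of stable detectors, and
that $\bar t_s=0$. Then $\cost(s)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (2), put $z_0=0$. Let $z$ be a cycle in $B$ representing
$t_s$. The chain map $C_*(\wt B)\to C_*(\R^b)$ is surjective. After
changing $z$ by a boundary, we may therefore assume that
$\psi_*z=\psi_*z_0$.

\emph{Step 1: pairing the simplices.} By right exactness, $z-z_0$ is a
sum of terms of two kinds. The first is $(\sigma-\sigma')\otimes a$,
where $\psi$ maps $\sigma$ and $\sigma'$ onto the same oriented
$j$-simplex of $\R^b$. The second is $\sigma\otimes a$, where $\psi$
identifies two vertices of $\sigma$.

Let $B'$ be the barycentric subdivision of $B^{(j)}$, and let $\Delta$
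be one barycentric simplex of a regular $j$-simplex of $B$. There is a
folding map $B'\to\Delta$, which sends the barycenters of
$i$-simplices to the $i$-th vertex and is isometric on simplices. Its
inverse parametrizes each $j$-simplex of $B'$ by $\Delta$.

In a term of the first kind, the barycentric simplices of $\sigma$ and
$\sigma'$ correspond to one another. In a term of the second kind,
transposing the two identified vertices pairs off the barycentric
simplices with opposite signs. So, after subdivision,
\[
z=z_0+\sum_{r=1}^\rho(\sigma_r-\sigma'_r)\otimes a_r,
\qquad \psi\circ\sigma_r=\psi\circ\sigma'_r ,
\]
where $\sigma_r,\sigma'_r:\Delta\to\wt B'$ are such parametrizations.
We may assume $\rho\ge1$.

\emph{Step 2: a new base.} Take the graph $\Gamma$ for this $\rho$,
and give its edges length $1/\ell$. Build a complex $Y$ over $\Gamma$
as follows. Over each terminal $x$ place a copy $B_x$ of $B'$. Over
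each other vertex place a copy of $\Delta$. Over each edge $e$ place
the metric prism $\Delta\times e$. The prisms are attached to the
copies of $\Delta$ by the identity. At a terminal $x$, the outgoing
leg of index $r$ is attached to $B_x$ by $\sigma_r$, and the incoming
one by $\sigma'_r$.

The same construction with $\wt B'$ and $\pi\times\Delta$ defines
$\wt Y$. On the prisms of index $r$, define $\psi$ by projecting to
$\Delta$ and applying $\psi\sigma_r=\psi\sigma_r'$, and extend
equivariantly. This map is affine and $1$-Lipschitz on cells. To see
that a triangulation of $Y$ is a base, we show that every piecewise
linear loop of length less than $1$ is contractible.

The projection of such a loop to $\Gamma$ is shorter than any circuit,
and hence null-homotopic. So the loop lifts to the covering of $Y$
induced by the universal covering of $\Gamma$. There it lies over a
finite tree. We remove the leaves of this tree one at a time, without
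increasing the length of the loop.

If the leaf is not a terminal, project its prism to the other end. If
the leaf is a terminal, the corresponding copy of $B'$ is attached to
the rest along a single simplex. Folding gives a length-preserving
retraction of $B'$ onto that simplex. Each arc of the loop in this
copy has its endpoints in the simplex. The arc and its folded image
form a loop of length less than $2$, so they are homotopic relative to
the endpoints. Replace the arcs by their folded images, and then
project the prism as before. In the end the loop lies in one copy of
$\Delta$ or $B'$, where it is contractible.

\emph{Step 3: a cheap cycle.} Let $z_x$ and $z_{0,x}$ be the copies of
$z$ and $z_0$ in $B_x$. The cycle $\sum_xz_x\otimes f_x$, with
coefficients in $W_s\otimes G$, represents $t_s\otimes y$.

Let $\Theta_r$ be the part of $\Theta$ on the edges of index $r$. It
has no boundary at the vertices $(r,x)$, and its coefficient on the
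legs at $x$ is $f_x$. Hence
\[
\partial(\Delta\times\Theta_r)=\partial\Delta\times\Theta_r
\pm\sum_x(\sigma_r-\sigma'_r)_x\otimes f_x .
\]
It follows that $t_s\otimes y$ is also represented by
\begin{equation}\label{e:cheap}
\sum_xz_{0,x}\otimes f_x\ \pm\
\sum_r(\partial\Delta\times\Theta_r)\otimes a_r .
\end{equation}

In case (1), enlarge the detector by $G$, using Lemmas \ref{l:code}
and~\ref{l:graph}. The first sum in \eqref{e:cheap} has cost at most
$2\cost(z_0)$. The second involves $4\rho D$ edges of length $1/\ell$,
with coefficients of weight $O(1/D)$. Its cost is $O(1/\ell)$, where
the constant does not depend on $p$.

In case (2), the module $W_s$ is a rational vector space. Apply
\eqref{e:rational} to the coefficients in \eqref{e:cheap}. The result
represents $t_s$, and its cost is again $O(1/\ell)$. Let $p\to\infty$.
\end{proof}

\section{Fibers of the Abel--Jacobi map}\label{s:aj}

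For a single ordinary detector, the class $\bar t_s$ need not visibly
vanish when $j$ fails to be an Abel--Jacobi degree. We show that it
can nevertheless be made cheap. The first step is to pass from finite
covers to arbitrary ones.

\begin{lemma}\label{l:finite}
Suppose that $j$ is not an Abel--Jacobi degree, and let
$P=A[\Omega]^w$ for a $\pi$-set $\Omega$. Then the map
$\psi^*:H^j(T;P^N)\to H^j(M;P)$ is zero.
\end{lemma}

\begin{proof}
Suppose that some class has non-zero image. We may assume that
$\Omega$ is transitive. Let $N'=N\cap\ker w$, so that $\pi/N'$ is a
finitely generated abelian group. The map factors through
$H^j(M;P^{N'})$. The module $P^{N'}$ is spanned by the sums over
finite $N'$-orbits, so it is zero or isomorphic to
$A[N'\backslash\Omega]^w$. We may therefore assume that $N'$ acts
trivially on $\Omega$.

Now $C^j(M;P)/\delta C^{j-1}(M;P)$ is a finitely generated module over
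the finitely generated commutative ring $\Z[\pi/N']$. Such modules are
residually finite, by Krull's intersection theorem and the
Nullstellensatz. So our class survives in the coinvariants of some
finite index subgroup of $\pi/N'$, on which we may take $w$ to be
trivial. Replacing $\Omega$ by its quotient by this subgroup, we may
assume that $\Omega=\pi/\pi'$, with $\pi'$ normal of finite index.

Let $M'$ be the corresponding cover. By Shapiro's lemma, our map is
\[
H^j\big(T';(A^w)^{N\cap\pi'}\big)\to H^j(M';A^w).
\]
If $M'$ is orientable over $A$, then $j$ is an Abel--Jacobi degree.
Otherwise $A=\Z$ and, since the source is non-zero, $w$ descends to a
non-trivial character of $\Lambda'$. Let $\widehat T\to T'$ and
$\widehat M\to M'$ be the double covers defined by $w$. The sequence
$0\to\Z\to\Z[\Z_2]\to\Z^w\to0$ gives an exact sequence
\[
H^j(\widehat T;\Z)\to H^j(T';\Z^w)\to H^{j+1}(T';\Z)\to
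H^{j+1}(\widehat T;\Z).
\]
The last map is injective, so the first is onto. By naturality,
$H^j(\widehat T;\Z)\to H^j(\widehat M;\Z)$ is non-zero. Since
$\widehat M$ is an orientable finite regular cover of $M$, again $j$
is an Abel--Jacobi degree. This is a contradiction.
\end{proof}

\begin{prop}\label{p:aj}
Suppose that $1\le j\le n-2$ is not an Abel--Jacobi degree. Then there
are ordinary detectors of degree $k=n-j$ for which the one-letter word
$s$ has arbitrarily small cost.
\end{prop}

\begin{proof}
\emph{Step 1: the fiber chains.} Order the vertices of $M$ and orient
$\wt M$. For a $j$-simplex $\sigma$ of $\wt M$, let
$\sigma^*\in C_k(\wt M)$ be the signed sum of the back $k$-faces of
the $n$-simplices whose front face is $\sigma$.

Let $\tau$ range over the chosen representatives of the $j$-simplices
of $\R^b$. Choose oriented representatives $\sigma$ of the
$\pi$-orbits of $j$-simplices of $\wt M$, so that $\psi(\sigma)$ is
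either degenerate or one of the $\tau$. Put
\[
\varphi_\tau=\sum_{\psi(\sigma)=\tau}\sigma^* .
\]
The formula for the cap product gives two facts, up to overall signs
which we ignore. First, for the standard detector $V_0$, the class
$\bar t_s$ is represented by $\sum\tau\otimes\varphi_\tau$. Second, if
$\xi=(\xi_\tau)$ is a $j$-cocycle on $T$ with values in $P^N$, where
$P=A[\Omega]^w$, then $\sum\varphi_\tau\otimes\xi_\tau$ is a cycle
dual to $\psi^*\xi$. By Lemma~\ref{l:finite}, it is a boundary in
$C_*(M;A[\Omega])$.

For each representative $(j+1)$-simplex $\eta$ of $\R^b$, write
$\partial\eta=\sum_\tau\lambda_{\eta\tau}\tau$, with the coefficients
lifted from $\Z\Lambda$ to $\Z\pi$. For a subset $N_0\subset N$,
consider the following conditions on a family $\xi_\tau\in P$:
\begin{equation}\label{e:cocycle}
\sum_\tau\lambda_{\eta\tau}\xi_\tau=0\ \text{ for all }\eta,
\qquad g\xi_\tau=\xi_\tau\ \text{ for all }\tau\text{ and }g\in N_0 .
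\end{equation}
For $N_0=N$, they say that $\xi$ is a cocycle with values in $P^N$.

\emph{Step 2: compactness.} Fix $0<\delta<1$. We claim that there is a
finite set $N_0$ with the following property. For all $A$ and
$\Omega$, if $\xi$ satisfies \eqref{e:cocycle} and has total
$\ell^1$-norm at most $1/\delta$, then
$\sum\varphi_\tau\otimes\xi_\tau$ is a boundary.

If not, there are counterexamples $(A_i,\Omega_i,\xi^i)$ for an
increasing sequence of finite sets exhausting $N$. After passing to a
subsequence, $A_i=A$ and
$\xi^i_\tau=\sum_l r_{\tau l}\,\omega^i_{\tau l}$, where the number of
terms and the coefficients do not depend on $i$.

Let $\Omega$ be the ultraproduct of the $\pi$-sets $\Omega_i$ along a
non-principal ultrafilter. The sequences $(\omega^i_{\tau l})_i$
define a family $\xi_\tau\in A[\Omega]$. An identity involving
finitely many elements of $\pi$ and of $\Omega$ holds in $A[\Omega]$
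if and only if it holds in $A[\Omega_i]$ for almost all $i$. Thus
$\xi$ satisfies \eqref{e:cocycle} for all of $N$, and
$\sum\varphi_\tau\otimes\xi_\tau$ is a boundary by Step~1. This is
again an identity of the same kind, so it holds for almost all $i$.
The contradiction proves the claim.

\emph{Step 3: the detector.} Let $V$ be the direct sum of $V_0$ and
the free $\Z\pi$-module with basis $e_\eta$ and $e_{\tau,g}$, where
$g\in N_0$. Let $u$ be the image of the tautological class of $V_0$.
In $V^w$, put
\[
\hat\varphi_\tau=\varphi_\tau+\sum_\eta\bar\lambda_{\eta\tau}e_\eta
+\sum_{g\in N_0}(g^{-1}-1)e_{\tau,g},
\]
where the bar is the involution of $\Z\pi$ inverting group elements.
Give weight $\delta$ to the non-zero translates of the
$\pm\hat\varphi_\tau$, and weight $1$ to all other non-zero elements.

Suppose that $\|\la u,\zeta\ra\|<1$. Then, in
$(V\otimes A[\Omega])_\pi=(V^w\otimes P)_\pi$, we have
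\[
\la u,\zeta\ra=\sum\hat\varphi_\tau\otimes\xi_\tau ,
\]
where $\xi$ has norm less than $1/\delta$. The left side lies in the
summand given by $V_0$. The vanishing of the other components is
exactly \eqref{e:cocycle}. The $V_0$-component says that
$\sum\varphi_\tau\otimes\xi_\tau$ represents $\zeta$. By Step~2,
$\zeta=0$. So $(V,u)$ is an ordinary detector.

Finally, regard each $\tau$ as the simplex $1\times\tau$ of $\wt B$,
and put $z_0=\sum\tau\otimes\hat\varphi_\tau$. Its cost is at most
$C\delta$, where $C$ depends only on $B$. In $C_j(T;(V^w)_N)$ we have
\[
\psi_*z_0=\sum_\tau\tau\otimes\varphi_\tau
+\sum_\eta\partial\eta\otimes e_\eta ,
\]
which represents $\bar t_s$. Now apply Proposition~\ref{p:base}(1),
and let $\delta\to0$.
\end{proof}

\section{Systolic category and LS category}\label{s:ls}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The lower bound follows from Proposition~\ref{p:lower}. For the upper
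bound, fix $\eps>0$. If $n-k$ is an Abel--Jacobi degree, start with
the standard detector in degree $k$. Otherwise, use
Proposition~\ref{p:aj} to choose one whose one-letter word has cost
less than $\eps$. Then apply Proposition~\ref{p:product} in turn to
each of the finitely many words of length at least $2$ that contain an
ordinary detector, making their costs less than $\eps$. Enlargements
preserve all earlier bounds.

The remaining words have costs bounded independently of $\eps$. We
check that each of them either has cost zero or satisfies
$L^s=L^\kappa$ for a basic partition $\kappa$.

For the empty word, $t_s$ is the image of $[M]$ in $H_n(\pi;\Z^w)$. It
vanishes unless $M$ is essential, in which case we get a partition of
type (1).

A single ordinary detector for which $j$ is an Abel--Jacobi degree
gives a partition of type (3).

Let $s$ be a non-empty word of stable detectors. If $\bar t_s=0$, then
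$\cost(s)=0$. This follows from Proposition~\ref{p:base}(2) when
$j\ge1$, and from $t_s=\bar t_s$ when $j=0$. Suppose that
$\bar t_s\ne0$. The homology of a torus with coefficients in $\Q$
twisted by a non-trivial character vanishes, so $M$ is orientable.
Then $\bar t_s$ is, up to sign, the multilinear form
\[
(\alpha,\omega_1,\dots,\omega_m)\mapsto
\la\psi^*\alpha\smile\omega_1\smile\dots\smile\omega_m,[M]\ra
\]
on $H^j(T;\Q)\times\prod H^{k_i}(M;\Q)$. Since $H^*(T;\Q)$ is
generated in degree one, the partition $(1,\dots,1,k_1,\dots,k_m)$ is
basic of type (2).

Proposition~\ref{p:upper} now gives
$\VV(L)\le C\max L^\kappa+\eps\sum_sL^s$. Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:unstable}]
Repeat Sections \ref{s:det}--\ref{s:group} with $\Lambda$ replaced by
the trivial group and with the stable detectors omitted. The proof of
Proposition~\ref{p:upper} still bounds the homotopy systole and the
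homology systoles of all covers. Take $L_1=1$ and $L_k=L$ for
$k\ge2$.

Since $T$ is now a point, Proposition~\ref{p:base}(1) applies to every
one-letter word with $z_0=0$. Proposition~\ref{p:product} applies to
all longer words. So every non-empty word can be given arbitrarily
small cost. Let $C(M)$ be the cost of the empty word.
\end{proof}

The \emph{multiplicity vector} of a partition records how many times
each part occurs.

\begin{cor}\label{c:hull}
A partition of size at least $2$ is categorical if and only if its
multiplicity vector lies in the convex hull of those of the basic
partitions.
\end{cor}

\begin{proof}
If the vector lies in the hull, the inequality is a weighted geometric
mean of basic ones. Conversely, if $\kappa$ is categorical, then
$L^\kappa\le C\,\VV(L)$ for all $L$. By Theorem~\ref{t:main},
$L^\kappa\le C'\max L^{\kappa'}$, where $\kappa'$ ranges over the
basic partitions. If $\kappa$ were outside the hull, this would fail
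as $\log L$ tends to infinity in the direction of a separating linear
functional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:formula}]
Size is a linear function of the multiplicity vector. By
Corollary~\ref{c:hull}, $\syscat M$ is the largest size of a basic
partition, or $1$ if there is none. Partitions of type (2) occur only
for orientable $M$. In that case, by Poincar\'e duality, a longest
non-zero product of rational classes lies in degree $n$.
\end{proof}

\begin{remark}
Let $M$ be orientable with $b\ge1$. Gromov's condition, used in
\cite{DKR2}, is that the fiber class $[\ov F]\in H_{n-b}(\ov M;\Z)$ in
the maximal free abelian cover be non-zero. This holds if and only if
$b$ is an Abel--Jacobi degree. Indeed, $[\ov F]$ is dual to the
pullback of the generator of $H^b(T;\Z\Lambda)$. If it is non-zero,
apply Lemma~\ref{l:finite} with $\Omega=\Lambda$. If it is zero, so
are all pullbacks in degree $b$, since $H^b(T';A)$ is generated by the
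image of that generator under $\Z\Lambda\to A[\Lambda/\Lambda']$. In
particular, a non-zero fiber class survives in a finite cover, as
asked in \cite{KR2}.
\end{remark}

We turn to Theorem~\ref{t:four}. For an orientable $4$-manifold, the
two categories agree if it is essential \cite{KR1} or if its
fundamental group is free \cite{DKR2}. The following corollary covers
all the other cases.

\begin{cor}\label{c:four}
Let $M$ be an inessential orientable $4$-manifold with non-free
fundamental group. Then $\cat M=3$, whereas
\[
\syscat M=
\begin{cases}
3&\text{if $2$ is an Abel--Jacobi degree},\\
1&\text{if $M$ is a rational homology sphere},\\
2&\text{otherwise}.
\end{cases}
\]
\end{cor}

\begin{proof}
A non-free fundamental group forces $\cat M\ge3$ \cite{DKR1}, and an
inessential $n$-manifold has $\cat M<n$ \cite{KR1}. A non-zero product
of four classes of positive degree would make $M$ essential. A
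non-zero product of three such classes contains two of degree one, so
it makes $2$ an Abel--Jacobi degree. Now apply
Theorem~\ref{t:formula}.
\end{proof}

An orientable $4$-manifold with finite cyclic fundamental group is
inessential, since $H_4(\Z_q;\Z)=0$. Thus an Enriques surface has
$\syscat=2$ and $\cat=3$. Surgery on the circle factor in
$S^1\times L(q,1)$, $q\ge2$, gives a rational homology sphere with
$\syscat=1$ and $\cat=3$. The first example realizes the strict
inequality left open in \cite{DKR2}. The second shows that the pair of
values $(1,3)$ has to be added to the possibilities listed in
\cite[Corollary~5.3]{DKR2}.

\begin{cor}\label{c:rp}
Let $d,m\ge2$. Then $\syscat(\RP^d\times S^m)$ equals $1$ if $d$ is
even, and $2$ if $d$ is odd.
\end{cor}

\begin{proof}
The manifold is inessential and has $b=0$. It is orientable exactly
when $d$ is odd, and then its rational cup-length is $2$.
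\end{proof}

This completes the proof of Theorem~\ref{t:four}. The mod $2$
cup-length of $\RP^d\times S^m$ is $d+1$. Thus
Corollary~\ref{c:rp} disproves two conjectures of \cite{KR1}: the
inequality $\sys_1^2\sys_m\le C\vol$ on $\RP^2\times S^m$, and the
lower bound for $\syscat$ by the cup-length with torsion coefficients.

\begin{thebibliography}{DKR2}

\bibitem[ABG]{ABG} H.~Alpert, A.~Balitskiy, L.~Guth, Systolic
almost-rigidity modulo 2, arXiv:2206.01968.

\bibitem[Ba1]{Ba1} I.~Babenko, Asymptotic invariants of smooth
manifolds, \emph{Russian Acad. Sci. Izv. Math.} \textbf{41} (1993),
1--38.

\bibitem[Ba2]{Ba2} I.~Babenko, Forte souplesse intersystolique de
vari\'et\'es ferm\'ees et de poly\`edres, \emph{Ann. Inst. Fourier}
\textbf{52} (2002), 1259--1284.

\bibitem[BB]{BB} I.~Babenko, F.~Balacheff, Systolic volume of homology
classes, arXiv:1009.2835.

\bibitem[BaK]{BaK} I.~Babenko, M.~Katz, Systolic freedom of orientable
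manifolds, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{31} (1998),
787--809.

\bibitem[BK]{BK} V.~Bangert, M.~Katz, Stable systolic inequalities and
cohomology products, \emph{Comm. Pure Appl. Math.} \textbf{56} (2003),
979--997.

\bibitem[BG]{BG} J.~Bourgain, A.~Gamburd, Uniform expansion bounds for
Cayley graphs of $\SL_2(\mathbb F_p)$, \emph{Ann. of Math.}
\textbf{167} (2008), 625--642.

\bibitem[Br]{Br} M.~Brunnbauer, On manifolds satisfying stable
systolic inequalities, arXiv:0708.2589.

\bibitem[DKR1]{DKR1} A.~Dranishnikov, M.~Katz, Yu.~Rudyak, Small
values of the Lusternik--Schnirelmann category for manifolds,
\emph{Geom. Topol.} \textbf{12} (2008), 1711--1727.

\bibitem[DKR2]{DKR2} A.~Dranishnikov, M.~Katz, Yu.~Rudyak,
Cohomological dimension, self-linking, and systolic geometry,
arXiv:0807.5040.

\bibitem[DR]{DR} A.~Dranishnikov, Yu.~Rudyak, Stable systolic category
of manifolds and the cup-length, arXiv:0812.4637.

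\bibitem[Ep]{Ep} D.~B.~A.~Epstein, The degree of a map, \emph{Proc.
London Math. Soc.} \textbf{16} (1966), 369--383.

\bibitem[Fe]{Fe} H.~Federer, Real flat chains, cochains, and
variational problems, \emph{Indiana Univ. Math. J.} \textbf{24}
(1974), 351--407.

\bibitem[FF]{FF} H.~Federer, W.~Fleming, Normal and integral currents,
\emph{Ann. of Math.} \textbf{72} (1960), 458--520.

\bibitem[Fr]{Fr} M.~Freedman, $\Z_2$-systolic-freedom, \emph{Geom.
Topol. Monogr.} \textbf{2} (1999), 113--123.

\bibitem[FH]{FH} M.~Freedman, M.~Hastings, Building manifolds from
quantum codes, arXiv:2012.02249.

\bibitem[Gr]{Gr} M.~Gromov, Filling Riemannian manifolds, \emph{J.
Differential Geom.} \textbf{18} (1983), 1--147.

\bibitem[IK]{IK} S.~Ivanov, M.~Katz, Generalized degree and optimal
Loewner-type inequalities, \emph{Israel J. Math.} \textbf{141} (2004),
221--233.

\bibitem[KR1]{KR1} M.~Katz, Yu.~Rudyak, Lusternik--Schnirelmann
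category and systolic category of low dimensional manifolds,
\emph{Comm. Pure Appl. Math.} \textbf{59} (2006), 1433--1456.

\bibitem[KR2]{KR2} M.~Katz, Yu.~Rudyak, Bounding volume by systoles of
$3$-manifolds, arXiv:math/0504008.

\bibitem[KS]{KS} M.~Katz, A.~Suciu, Volume of Riemannian manifolds,
geometric inequalities, and homotopy theory, arXiv:math/9810172.

\bibitem[LR]{LR} T.~Leighton, S.~Rao, Multicommodity max-flow min-cut
theorems and their use in designing approximation algorithms,
\emph{J. ACM} \textbf{46} (1999), 787--832.

\end{thebibliography}

\end{document}
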